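\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amstext,amssymb,amsopn,amsthm,mathrsfs}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theor}{Theorem}[section]
\newtheorem{propo}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}

\newcommand{\R}{\mathbb{R}^d}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sch}{\mathscr{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A logarithmic weak type bound for maximal operators]
{A logarithmic weak type bound for the Hardy-Littlewood and Dunkl maximal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the centered Hardy-Littlewood maximal operator over Euclidean balls in $\R$ is of
weak type $(1,1)$ with constant $O(\log d)$. When the radii are restricted to a lacunary sequence,
the constant is bounded independently of $d$. Both results are established in the Dunkl setting,
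for every finite reflection group and every nonnegative multiplicity function, with $d$ replaced
by the homogeneous dimension. The logarithmic bound carries over to the heat semigroup maximal
operator of the Dunkl harmonic oscillator. The main tool is a nonlinear energy inequality for the
Euler-Poisson-Darboux equation, which holds for $L^1$ data with an absolute constant.
\end{abstract}
\maketitle

\section{Introduction} \label{sec:intro}

In \cite{NS} Nowak and Stempak obtained weak type $(1,1)$ estimates for the Riesz transforms and
for the heat semigroup maximal operator of the Dunkl harmonic oscillator, in the case of the group
$\mathbb{Z}_2^d$. Their arguments rest on the theory of spaces of homogeneous type, so the
resulting constants depend on the dimension and on the multiplicity function. Behind such endpoint
estimates stands the maximal theorem of Hardy and Littlewood, and the size of the constant in that
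theorem is a long-standing problem already in the absence of reflections.

Let $R\subset\R$ be a root system normalized by $\langle\beta,\beta\rangle=2$, with a positive
subsystem $R_+$, reflections $\sigma_\beta$ and reflection group $G$. Let $k\colon R\to[0,\infty)$
be $G$-invariant. The Dunkl operators \cite{Du} and the Dunkl Laplacian are
$$
T_j^kf(x)=\partial_jf(x)+\sum_{\beta\in R_+}k(\beta)\beta_j
\frac{f(x)-f(\sigma_\beta x)}{\langle\beta,x\rangle},\qquad
\Delta_k=\sum_{j=1}^d(T_j^k)^2 .
$$
The associated weight and its homogeneous dimension are
$$
w_k(x)=\prod_{\beta\in R_+}|\langle\beta,x\rangle|^{2k(\beta)},\qquad
N=d+2\sum_{\beta\in R_+}k(\beta).
$$
Denote by $\B_r$ the Dunkl convolution with the normalized indicator of the ball $B(0,r)$.
Following Thangavelu and Xu \cite{TX}, the Dunkl maximal operator is
$$
M_kf=\sup_{r>0}\B_r|f|.
$$
For $k\equiv0$ we have $N=d$, and $M_0$ is the centered Hardy-Littlewood maximal operator over
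Euclidean balls.

In this article we show that there is an absolute constant $C$ such that
\begin{equation}\label{main}
w_k\big(\{x\in\R: M_kf(x)>\lambda\}\big)\le \frac{C\log(N+1)}{\lambda}\int_{\R}|f|\,dw_k,
\qquad \lambda>0,
\end{equation}
for all $d$, $R$ and $k$. We also show that the logarithm can be dropped when the supremum is taken
over a lacunary sequence of radii. The Euclidean case is the principal instance of both statements.

Let us recall what is known in that case. Stein \cite{St} discovered that the $L^p$ norms of $M_0$,
$p>1$, are bounded in $d$. Stein and Str\"omberg \cite{StS} proved the weak type $(1,1)$ inequality
with constant $O(d)$ and asked whether the constant can be taken independent of $d$. For cubes in
place of balls the answer is negative, as shown by Aldaz \cite{Al}. Naor and Tao \cite{NT} proved
that the bound $O(d\log d)$, which covering arguments give for all norms, is sharp in a natural
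class of metric measure spaces. To our knowledge, the only improvement in the literature of the
order $O(d)$ for Euclidean balls is the recent bound $O(\sqrt d\log d)$ of Spector and Stockdale
\cite{SS}, which they deduce from a bound $O(\log d)$ for the heat maximal operator. (We quote that
preprint from memory, and no result of it is used below.) The pointwise comparison of $M_0$ with
the heat maximal operator costs a factor of order $\sqrt d$, so this route cannot lead below
$O(\sqrt d)$. For lacunary radii the known bound is $O(\log d)$, see Men\'arguez and Soria
\cite{MS} and \cite{NT}.

In the Dunkl setting the weak type of $M_k$ was proved in \cite{TX}, and Deleaval \cite{De}
obtained the constant $O(N)$. We also mention that the corresponding question for the Riesz
transforms was recently settled by Ouyang, Spector and Stockdale \cite{OSS}, by means of an
obstacle problem; see Mukherjee \cite{Mu} for the Dunkl setting.

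Our method works with the ball averages themselves. As a function of $(x,r)$, the average
$u=\B_rf(x)$ solves the Euler-Poisson-Darboux equation, a wave equation with damping coefficient
$(N+1)/r$. If $f\ge0$, then $r^Nu$ increases with $r$, so $\partial_ru\ge-Nu/r$. We insert the
weight $(1+u)^{-5/4}$ into a wave energy. This produces an error term, but the lower bound for
$\partial_ru$ makes the harmful part of the error smaller than the damping. Since the weight is
integrable in $u$, the initial energy is controlled by the $L^1$ norm of $f$. It follows that a
truncation of $u$, averaged over radii of relative width about $1/N$, satisfies the estimates
typical of a \emph{parabolic} equation with $L^1$ data. We then pass through the $O(\log N)$ dyadic
scales between the relative widths $1/N$ and $1$, and at the last scale the maximal ergodic theorem
applies.

Several ingredients are classical. The use of the ergodic theorem goes back to \cite{StS}. Energy
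estimates for truncations are standard for parabolic equations with $L^1$ data, see Boccardo and
Gallou\"et \cite{BG}. The passage from energy bounds to regularity in time is in the spirit of the
trace theorems in \cite{LM}, and the chaining is of Rademacher-Menshov type. The new element is the
energy inequality of Lemma \ref{lem:energy}. We do not settle the question of Stein and Str\"omberg:
whether the logarithm in \eqref{main} can be removed remains open.

The paper is arranged as follows. Section \ref{sec:prel} collects the facts from Dunkl theory that
we need. In Section \ref{sec:balls} we write down the equations for the ball averages and compare
their long means with ergodic means. Section \ref{sec:main} contains the main results (Theorems
\ref{thm:main} and \ref{thm:lac}), which are deduced there from an a priori estimate (Theorem
\ref{thm:key}), and an application to the Dunkl harmonic oscillator (Proposition \ref{prop:osc}).
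The a priori estimate is proved in Section \ref{sec:energy}.

We write $\|\cdot\|_p$ for the norm in $L^p(\R,w_k)$ and $\langle\cdot,\cdot\rangle_k$ for the
pairing with respect to the measure $dw_k=w_k(x)\,dx$. The Euclidean norm is $\|\cdot\|$, and
$\Sch$ is the space of real-valued Schwartz functions on $\R$. The notation $X\lesssim Y$ means
that $X\le CY$ with an \emph{absolute} constant $C$. In particular, $C$ does not depend on $d$, $R$
or $k$.

\section{The general setting} \label{sec:prel}

Background for this section can be found in \cite{R2}. The Dunkl transform is unitary on
$L^2(\R,w_k)$ and is an automorphism of the Schwartz space \cite{dJ}. It turns $-\Delta_k$ into
multiplication by $\|\xi\|^2$. We denote by $\D$ the corresponding nonnegative self-adjoint
extension of $-\Delta_k$.

The heat semigroup $e^{-t\D}$ preserves positivity and is contractive on $L^p(\R,w_k)$,
$1\le p\le\infty$, see \cite{R1}. Hence the maximal ergodic theorem of Hopf, Dunford and Schwartz
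\cite[Section VIII.7]{DS} applies. It says that for $0\le f\in\Sch$ the function
$$
f^*=\sup_{T>0}\frac1T\int_0^Te^{-t\D}f\,dt
$$
satisfies
\begin{equation}\label{hopf}
w_k(\{f^*>\lambda\})\le\frac2\lambda\|f\|_1,\qquad\lambda>0.
\end{equation}

For $\nu\ge-1/2$ let
$$
j_\nu(z)=\sum_{n=0}^\infty\frac{\Gamma(\nu+1)}{n!\,\Gamma(n+\nu+1)}\Big(-\frac{z^2}{4}\Big)^n
$$
be the normalized Bessel function. It is bounded by $1$ on the real line. Termwise differentiation
and integration give
\begin{equation}\label{bessel}
j_\nu'(z)=-\frac{z}{2\nu+2}\,j_{\nu+1}(z),\qquad
zj_{\nu+1}'(z)=(2\nu+2)\big(j_\nu(z)-j_{\nu+1}(z)\big),
\end{equation}
and Weber's formula
\begin{equation}\label{weber}
e^{-tz^2}=\frac{2}{\Gamma(\nu+1)}\int_0^\infty j_\nu(rz)
\Big(\frac{r^2}{4t}\Big)^{\nu+1}e^{-r^2/(4t)}\,\frac{dr}{r},\qquad t>0.
\end{equation}
By the first identity in \eqref{bessel}, all derivatives of $j_\nu(r\|\xi\|)$ in $(r,\xi)$ grow at
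most polynomially. Therefore, for $f\in\Sch$, the map $r\mapsto j_\nu(r\sqrt{\D})f$ is smooth from
$\mathbb{R}$ into $\Sch$.

The spherical means and the ball averages are the operators
$$
\mathcal{S}_r=j_{N/2-1}(r\sqrt{\D}),\qquad \B_r=j_{N/2}(r\sqrt{\D}),\qquad r>0.
$$
For $k\equiv0$ these are the usual means over spheres and balls. We rely on the following theorem
of R\"osler \cite[Theorem 4.1]{R3}, which is obvious when $k\equiv0$:
\begin{equation}\label{pos}
0\le f\in\Sch\quad\Longrightarrow\quad \mathcal{S}_rf\ge0\quad\text{for all } r>0.
\end{equation}
The second identity in \eqref{bessel} shows that
\begin{equation}\label{sonine}
\partial_r\big(r^N\B_rf\big)=Nr^{N-1}\mathcal{S}_rf,
\end{equation}
so $\B_r$ preserves positivity as well. The integral kernel of $w_k(B(0,r))\B_r$ is the Dunkl
translate of the indicator of $B(0,r)$, and it takes values in $[0,1]$; see \cite[Theorem 5.1]{R3}
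and \cite{TX}. Thus $\B_r$ maps $L^1(\R,w_k)$ into bounded continuous functions, and
\begin{equation}\label{ultra}
\|\B_rf\|_\infty\le\frac{\|f\|_1}{w_k(B(0,r))}.
\end{equation}

We shall need a chain rule for the quadratic form of $\D$. Recall that for $g,h\in\Sch$
\begin{align*}
\langle\D g,h\rangle_k=&\int_{\R}\nabla g\cdot\nabla h\,dw_k\\
&+\sum_{\beta\in R_+}k(\beta)\int_{\R}
\frac{(g(x)-g(\sigma_\beta x))(h(x)-h(\sigma_\beta x))}{\langle\beta,x\rangle^2}\,dw_k(x).
\end{align*}
To treat the two parts together, let $\Omega$ be the disjoint union of $\R$ and
$\R\times R_+\times[0,1]$. Equip it with the measure $\mu$ equal to $dw_k$ on the first component,
and to $k(\beta)\,dw_k(x)\,d\tau$ on each $\R\times\{\beta\}\times[0,1]$. To $g\in\Sch$ we attach
two functions $\widetilde g$ and $\delta g$ on $\Omega$. On the first component
$\widetilde g=g$ and $\delta g=\nabla g$. On the second,
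$$
\widetilde g(x,\beta,\tau)=(1-\tau)g(x)+\tau g(\sigma_\beta x),\qquad
\delta g(x,\beta,\tau)=\frac{g(x)-g(\sigma_\beta x)}{\langle\beta,x\rangle}.
$$
Both maps are linear, and the first one preserves positivity. The functions $\widetilde g$ are
bounded, and the functions $\delta g$ are bounded and rapidly decreasing in $x$, with bounds given
by Schwartz seminorms of $g$. In this notation
\begin{equation}\label{form}
\langle\D g,h\rangle_k=\int_\Omega\delta g\cdot\delta h\,d\mu .
\end{equation}
A reader interested only in the Euclidean case may take $\Omega=\R$, $\widetilde g=g$ and
$\delta=\nabla$ throughout.

\begin{lemma}\label{lem:chain}
The following statements hold.
\begin{itemize}
\item[(a)] Let $g_1,g_2,h\in\Sch$ with $g_1\ge0$, and let $\Psi$ be smooth on
$[0,\infty)\times\mathbb{R}$ with $\Psi(0,0)=0$. Then
$$
\langle\Psi(g_1,g_2),\D h\rangle_k=\int_\Omega
\big[\partial_1\Psi(\widetilde g_1,\widetilde g_2)\,\delta g_1
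+\partial_2\Psi(\widetilde g_1,\widetilde g_2)\,\delta g_2\big]\cdot\delta h\,d\mu .
$$
\item[(b)] There is a linear contraction $\Pi_1\colon L^1(\mu)\to L^1(\R,w_k)$ such that
$\int_\Omega H\widetilde g\,d\mu=\langle\Pi_1H,g\rangle_k$ for all $g\in\Sch$.
\item[(c)] There is a linear contraction $\Pi_2\colon L^2(\mu)\to L^2(\R,w_k)$ such that
$\int_\Omega K\cdot\delta g\,d\mu=\langle\Pi_2K,\D^{1/2}g\rangle_k$ for all $g\in\Sch$.
Here $K$ is $\R$-valued on the first component of $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply \eqref{form} to $\Psi(g_1,g_2)\in\Sch$ and $h$. On the first component use the
ordinary chain rule. On the second, $\delta h$ does not depend on $\tau$, and the fundamental
theorem of calculus gives
$$
\delta\big(\Psi(g_1,g_2)\big)=\int_0^1\big[\partial_1\Psi(\widetilde g_1,\widetilde g_2)\,\delta g_1
+\partial_2\Psi(\widetilde g_1,\widetilde g_2)\,\delta g_2\big]\,d\tau .
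$$
Since $w_k$ is $G$-invariant, (b) holds with
$$
\Pi_1H(x)=H(x)+\sum_{\beta\in R_+}k(\beta)\int_0^1
\big[(1-\tau)H(x,\beta,\tau)+\tau H(\sigma_\beta x,\beta,\tau)\big]\,d\tau .
$$
Finally, by \eqref{form} the map $\D^{1/2}g\mapsto\delta g$ is an isometry from a subspace of
$L^2(\R,w_k)$ into $L^2(\mu)$. Extend it to a contraction on $L^2(\R,w_k)$ and let $\Pi_2$ be the
adjoint. This proves (c).
\end{proof}

\section{Preliminaries on the ball averages} \label{sec:balls}

In this section we fix $0\le f\in\Sch$ and put
$$
\kappa=N+2\ge3 .
$$
We parametrize the radius by $r=e^{s/\kappa}$, $s\in\mathbb{R}$. A unit step in $s$ then changes
the volume of $B(0,r)$ by a bounded factor, while a step of length $\kappa$ multiplies $r$ by $e$.
Define
$$
u(s)=\B_rf=j_{N/2}(r\sqrt{\D})f,\qquad v(s)=j_{N/2+1}(r\sqrt{\D})f,\qquad
\eps(s)=\frac{r^2}{\kappa^2}.
$$
We write $u(x,s)$ for the value of $u(s)$ at $x$. The next lemma contains the Euler-Poisson-Darboux
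equation, written as a first order system.

\begin{lemma}\label{lem:system}
The maps $u,v\colon\mathbb{R}\to\Sch$ are smooth and converge to $f$ in $\Sch$ as $s\to-\infty$.
Moreover,
\begin{equation}\label{system}
\partial_su=-\eps\D v,\qquad \partial_sv=u-v,\qquad \partial_s\eps=\frac2\kappa\,\eps,
\end{equation}
and
\begin{equation}\label{onesided}
u\ge0,\qquad \partial_su\ge-u .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion was observed in Section \ref{sec:prel}. We have
$\partial_s=\kappa^{-1}r\partial_r$, and $2\nu+2=\kappa$ for $\nu=N/2$, so \eqref{system} follows
from \eqref{bessel}. By \eqref{pos} and \eqref{sonine}, $u\ge0$ and
$\partial_su=(N/\kappa)(\mathcal{S}_rf-u)\ge-u$.
\end{proof}

Means of $u$ over intervals of length comparable with $\kappa$ are controlled by $f^*$.

\begin{lemma}\label{lem:erg}
Let $C_0=12e^6$. For every $a\in\mathbb{R}$ and $x\in\R$,
$$
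\frac1\kappa\int_a^{a+3\kappa}u(x,s)\,ds\le C_0f^*(x).
$$
\end{lemma}

\begin{proof}
Let $\nu=N/2\ge1/2$, and let $X$ be a random variable with density $y^{\nu-1}e^{-y}/\Gamma(\nu)$ on
$(0,\infty)$. Then $\mathbb{E}X=\nu$ and $\mathbb{E}X^2=\nu(\nu+1)$, so the Paley-Zygmund
inequality gives
$$
\mathbb{P}(X\ge\nu/2)\ge\frac{\nu}{4(\nu+1)}\ge\frac1{12}.
$$
Integrating \eqref{weber} in $t$ and substituting $y=r^2/(4t)$ we get
$$
\frac1T\int_0^Te^{-t\D}f\,dt=\int_0^\infty\B_rf\;\frac{r^2}{2\nu T}\,
\mathbb{P}\Big(X\ge\frac{r^2}{4T}\Big)\,\frac{dr}r .
$$
Take $r_0=e^{3+a/\kappa}$ and $T=r_0^2/(2\nu)$. For $e^{-3}r_0\le r\le r_0$ we have
$r^2/(2\nu T)\ge e^{-6}$ and $r^2/(4T)\le\nu/2$. Since $\B_rf\ge0$ and $dr/r=ds/\kappa$, the lemma
follows.
\end{proof}

\section{Weak type bounds for the maximal operators} \label{sec:main}

We fix two auxiliary functions, independent of all parameters. The first is a nondecreasing
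$\varphi\in C^\infty(\mathbb{R})$ with $\varphi=0$ on $(-\infty,1]$ and $\varphi=1$ on
$[2,\infty)$. The second is a nonnegative $\rho\in C_c^\infty((0,1))$ with $\int\rho=1$. For
$0\le f\in\Sch$, and $u$ as in Section \ref{sec:balls}, we set
\begin{equation}\label{defU}
U(x,s)=\int_{\mathbb{R}}\rho(t-s)\,\varphi\big(u(x,t)\big)\,dt .
\end{equation}
The map $s\mapsto U(s)$ is smooth from $\mathbb{R}$ into $\Sch$. For a bounded interval $J$ we
write $U_J=|J|^{-1}\int_JU(s)\,ds$.

Two properties of $U$ are immediate from Section \ref{sec:balls}. By \eqref{onesided}, the function
$e^su(x,s)$ is nondecreasing in $s$. Since $2e^3<41$, this gives
\begin{equation}\label{high}
u(x,s_0)>41\quad\Longrightarrow\quad U(x,s)=1\ \text{ for all } s\in[s_0,s_0+2].
\end{equation}
Next, $\varphi(y)\le y$ for $y\ge0$, so Lemma \ref{lem:erg} yields
\begin{equation}\label{low}
U_I\le C_0f^*\qquad\text{whenever }\kappa\le|I|\le2\kappa .
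\end{equation}
It therefore remains to estimate the oscillation of $U$ in $s$ on intervals of length about
$\kappa$. This is done by means of the following a priori estimate, whose proof is postponed to
Section \ref{sec:energy}.

\begin{theor}\label{thm:key}
Let $0\le f\in\Sch$. There are continuous maps $F\colon\mathbb{R}\to L^1(\R,w_k)$ and
$Z\colon\mathbb{R}\to L^2(\R,w_k)$ such that
\begin{equation}\label{eqU}
\langle\partial_sU(s),g\rangle_k=\langle F(s),g\rangle_k
+\eps(s)^{1/2}\langle Z(s),\D^{1/2}g\rangle_k,\qquad s\in\mathbb{R},\quad g\in\Sch,
\end{equation}
and
\begin{equation}\label{key}
\int_{\mathbb{R}}\Big(\|F(s)\|_1+\|Z(s)\|_2^2+\eps(s)\|\D^{1/2}U(s)\|_2^2\Big)\,ds\lesssim\|f\|_1 .
\end{equation}
\end{theor}

Denote by $\Theta(I)$ the integral in \eqref{key} restricted to an interval $I$. On an interval $I$
with $|I|\le2\kappa$ we may freeze the coefficient $\eps$. Namely, if $a$ is the left endpoint of
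$I$, then $1\le\eps(s)/\eps(a)\le e^4$ for $s\in I$. Put
$$
\Lambda=(\eps(a)\D)^{1/2},\qquad P_h=e^{-h\Lambda^2},\qquad
Y(s)=\big(\eps(s)/\eps(a)\big)^{1/2}Z(s).
$$
The operators $P_h$, $h\ge0$, preserve $\Sch$ and are contractions on $L^1(\R,w_k)$. Theorem
\ref{thm:key} gives
\begin{equation}\label{frozen}
\langle\partial_sU,g\rangle_k=\langle F,g\rangle_k+\langle Y,\Lambda g\rangle_k,
\qquad s\in I,\quad g\in\Sch,
\end{equation}
and
\begin{equation}\label{frozen2}
\int_I\big(\|F\|_1+\|Y\|_2^2+\|\Lambda U\|_2^2\big)\,ds\lesssim\Theta(I).
\end{equation}
This notation is used in the proofs of the next two lemmas.

\begin{lemma}\label{lem:dyadic}
Let $m=\lceil\log_2\kappa\rceil$, and let $I$ be a dyadic interval of length $2^m$. Let $E_I$ be
the set of $x\in\R$ such that $|U_J(x)-U_I(x)|\ge1/2$ for some dyadic interval $J\subset I$ of
length $1$. Then
$$
w_k(E_I)\lesssim m\,\Theta(I).
$$
\end{lemma}

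\begin{proof}
Let $\mathcal{J}$ be the family of dyadic intervals $J\subset I$ with $|J|\ge2$. For
$J\in\mathcal{J}$ let $h=h_J=|J|/2$, and let $J_-$ and $J_+$ be the left and right halves of $J$.
Let $\chi_J$ be the function which vanishes at the endpoints of $J$, equals $1$ at its midpoint and
is linear on $J_\pm$. Integration by parts gives
$$
d_J:=U_{J_+}-U_{J_-}=\int_J\chi_J(s)\,\partial_sU(s)\,ds .
$$
Write $d_J=(1-P_h)d_J+P_hd_J$ and apply \eqref{frozen} with test functions of the form $P_hg$. We
obtain $d_J=a_J+b_J$, where
$$
a_J=(1-P_h)d_J+\int_J\chi_J\,\Lambda P_hY\,ds,\qquad b_J=\int_J\chi_J\,P_hF\,ds .
$$
Almost every point of $I$ lies in exactly $m$ members of $\mathcal{J}$, so
\begin{equation}\label{bsum}
\sum_{J\in\mathcal{J}}\|b_J\|_1\le m\int_I\|F\|_1\,ds\lesssim m\,\Theta(I).
\end{equation}
By the Cauchy-Schwarz inequality,
$$
\|a_J\|_2^2\lesssim\int_J\Big(\frac1h\|(1-P_h)U\|_2^2+h\|\Lambda P_hY\|_2^2\Big)\,ds .
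$$
Uniformly in $y\ge0$ we have
$$
\sum_{h\in2^{\mathbb{Z}}}\frac{(1-e^{-hy})^2}{h}\lesssim y,\qquad
\sum_{h\in2^{\mathbb{Z}}}hy\,e^{-2hy}\lesssim1 .
$$
Summing over $J$ and using the spectral theorem, we find that
\begin{equation}\label{asum}
\sum_{J\in\mathcal{J}}\|a_J\|_2^2\lesssim\int_I\big(\|\Lambda U\|_2^2+\|Y\|_2^2\big)\,ds
\lesssim\Theta(I).
\end{equation}

Now let $J_0\subset J_1\subset\ldots\subset J_m=I$ be dyadic intervals with $|J_i|=2^i$. Then
$U_{J_{i-1}}-U_{J_i}=\pm d_{J_i}/2$, and therefore
$$
2|U_{J_0}-U_I|\le\sum_{i=1}^m|d_{J_i}|\le
\sqrt m\,\Big(\sum_{J\in\mathcal{J}}|a_J|^2\Big)^{1/2}+\sum_{J\in\mathcal{J}}|b_J| .
$$
The right-hand side does not depend on $J_0$, and almost everywhere on $E_I$ one of its two terms
is at least $1/2$. Chebyshev's inequality gives
$$
w_k(E_I)\le4m\sum_{J\in\mathcal{J}}\|a_J\|_2^2+2\sum_{J\in\mathcal{J}}\|b_J\|_1,
$$
and we conclude by \eqref{bsum} and \eqref{asum}.
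\end{proof}

If only one value of $s$ is to be compared with $U_I$, then no logarithm appears.

\begin{lemma}\label{lem:single}
Let $s_0\in\mathbb{R}$ and $I=[s_0-\kappa,s_0]$. Then
$$
w_k\big(\{|U(s_0)-U_I|\ge1/2\}\big)\lesssim\Theta(I).
$$
\end{lemma}

\begin{proof}
Put $\chi(s)=(s-s_0+\kappa)/\kappa$. For $g\in\Sch$ let $g_s=P_{s_0-s}g$, so that
$\partial_sg_s=\Lambda^2g_s$. By \eqref{frozen},
$$
\frac{d}{ds}\big[\chi\langle U,g_s\rangle_k\big]=\frac1\kappa\langle U,g_s\rangle_k
+\chi\langle F,g_s\rangle_k+\chi\langle Y+\Lambda U,\Lambda g_s\rangle_k .
$$
Define $b=\int_I\chi P_{s_0-s}F\,ds$ and $a=U(s_0)-U_I-b$. Then $\|b\|_1\lesssim\Theta(I)$.
Integrating the last identity over $I$ we get
$$
\langle a,g\rangle_k=\frac1\kappa\int_I\langle(P_{s_0-s}-1)U,g\rangle_k\,ds
+\int_I\chi\langle Y+\Lambda U,\Lambda g_s\rangle_k\,ds .
$$
The spectral theorem shows that
$$
\|(1-P_h)U\|_2^2\le h\|\Lambda U\|_2^2,\qquad
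\int_0^\infty\|\Lambda P_hg\|_2^2\,dh\le\frac12\|g\|_2^2 .
$$
Hence, by the Cauchy-Schwarz inequality and \eqref{frozen2}, both terms in the formula for
$\langle a,g\rangle_k$ are bounded by a constant times $\Theta(I)^{1/2}\|g\|_2$. Thus
$a\in L^2(\R,w_k)$ and $\|a\|_2^2\lesssim\Theta(I)$. The set in question has measure at most
$16\|a\|_2^2+4\|b\|_1$.
\end{proof}

We can now prove the main results.

\begin{theor}\label{thm:main}
There is an absolute constant $C$ with the following property. For every $d\ge1$, every root system
in $\R$ and every multiplicity function $k\ge0$,
$$
w_k(\{M_kf>\lambda\})\le\frac{C\log(N+1)}{\lambda}\,\|f\|_1,\qquad f\in L^1(\R,w_k),\quad\lambda>0.
$$
In particular, the centered Hardy-Littlewood maximal operator over Euclidean balls in $\R$ is of
weak type $(1,1)$ with constant at most $C\log(d+1)$.
\end{theor}

\begin{proof}
Assume first that $0\le f\in\Sch$. By homogeneity we may take $\lambda=41$. Let $m$ and $E_I$ be as
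in Lemma \ref{lem:dyadic}, and note that $\kappa\le2^m\le2\kappa$.

Suppose that $M_kf(x)>41$ and $f^*(x)\le1/(2C_0)$. Then $u(x,s_0)>41$ for some $s_0$. The interval
$[s_0,s_0+2]$ contains a dyadic interval $J$ of length $1$, and $U_J(x)=1$ by \eqref{high}. Let $I$
be the dyadic interval of length $2^m$ containing $J$. By \eqref{low} we have $U_I(x)\le1/2$, so
$x\in E_I$. Consequently, by \eqref{hopf}, Lemma \ref{lem:dyadic} and \eqref{key},
\begin{align*}
w_k(\{M_kf>41\})&\le w_k\big(\{f^*>1/(2C_0)\}\big)+\sum_{|I|=2^m}w_k(E_I)\\
&\lesssim\|f\|_1+m\sum_{|I|=2^m}\Theta(I)\lesssim m\|f\|_1 .
\end{align*}
This is the required bound, since $m\lesssim\log(N+1)$.

For a general $f\in L^1(\R,w_k)$ choose $0\le f_n\in\Sch$ converging to $|f|$ in $L^1(\R,w_k)$. By
\eqref{ultra}, $\B_rf_n(x)\to\B_r|f|(x)$ for all $x$ and $r$. Hence
$M_kf\le\liminf_nM_kf_n$, and Fatou's lemma finishes the proof.
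\end{proof}

\begin{theor}\label{thm:lac}
There is an absolute constant $C$ with the following property. Let $d$, $R$ and $k\ge0$ be
arbitrary, and let $(r_j)_{j\in\mathbb{Z}}$ be positive numbers with $r_{j+1}\ge2r_j$. Then
$$
w_k\Big(\Big\{\sup_{j\in\mathbb{Z}}\B_{r_j}|f|>\lambda\Big\}\Big)\le\frac C\lambda\,\|f\|_1,
\qquad f\in L^1(\R,w_k),\quad\lambda>0.
$$
\end{theor}

\begin{proof}
As before, we may assume that $0\le f\in\Sch$ and $\lambda=41$. Put $s_j=\kappa\log r_j$ and
$I_j=[s_j-\kappa,s_j]$. Since $s_{j+2}-s_j\ge\kappa\log4>\kappa$, no point belongs to more than two
of the intervals $I_j$. If $\B_{r_j}f(x)>41$ and $f^*(x)\le1/(2C_0)$, then
$U(x,s_j)-U_{I_j}(x)\ge1/2$ by \eqref{high} and \eqref{low}. In view of \eqref{hopf} and Lemma
\ref{lem:single}, the level set has measure at most a constant times
$\|f\|_1+\sum_j\Theta(I_j)$. By \eqref{key}, this is $\lesssim\|f\|_1$.
\end{proof}

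We close the section with an application to the Dunkl harmonic oscillator
$L_k=-\Delta_k+\|x\|^2$. Let $\mathcal{L}_k$ be its self-adjoint extension defined by the
generalized Hermite functions, see \cite[Section 2]{NS}. The next result gives the unweighted
endpoint estimate of \cite[Theorem 3.1]{NS} for all reflection groups, with a logarithmic constant.

\begin{propo}\label{prop:osc}
For all $d$, $R$ and $k\ge0$, and for all $f\in L^1(\R,w_k)$ and $\lambda>0$,
$$
w_k\Big(\Big\{\sup_{t>0}\big|e^{-t\mathcal{L}_k}f\big|>\lambda\Big\}\Big)
\lesssim\frac{\log(N+1)}{\lambda}\,\|f\|_1 .
$$
The same estimate holds with $\mathcal{L}_k$ replaced by $\D$.
\end{propo}

\begin{proof}
Formula \eqref{weber} with $\nu=N/2$ expresses $e^{-t\D}$ as an average of the operators $\B_r$
with respect to a probability measure. By \eqref{ultra} this representation extends from $\Sch$ to
$L^1(\R,w_k)$. Thus $e^{-t\D}|f|\le M_kf$.

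Let $E_k$ be the Dunkl kernel, which is positive on $\R\times\R$, and let
$c_k=\int_{\R}e^{-\|x\|^2}\,dw_k(x)$. By \cite[Theorem 3.12 and Section 4]{R1}, the integral
kernels of $e^{-t\mathcal{L}_k}$ and $e^{-\tau\D}$ are, respectively,
\begin{gather*}
\frac{1}{c_k(2\sinh2t)^{N/2}}\exp\Big(-\frac{\coth2t}{2}\big(\|x\|^2+\|y\|^2\big)\Big)
E_k\Big(\frac{x}{\sinh2t},y\Big),\\
\frac{1}{c_k(4\tau)^{N/2}}\exp\Big(-\frac{\|x\|^2+\|y\|^2}{4\tau}\Big)
E_k\Big(\frac{x}{2\tau},y\Big).
\end{gather*}
For $2\tau=\sinh2t$ the ratio of the first to the second equals
$\exp(-\frac12(\|x\|^2+\|y\|^2)\tanh t)\le1$. Hence $|e^{-t\mathcal{L}_k}f|\le M_kf$ for all $t>0$,
and Theorem \ref{thm:main} applies.
\end{proof}

\section{Energy estimates for the ball averages} \label{sec:energy}

It remains to prove Theorem \ref{thm:key}. We keep the notation of Sections \ref{sec:balls} and
\ref{sec:main}, with $0\le f\in\Sch$ fixed. Since $u$ and $v$ are smooth maps into $\Sch$, all
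differentiations under the integral sign and all changes of the order of integration below are
legitimate.

For $y\ge0$ let
$$
\psi(y)=(1+y)^{-5/4},
$$
and define $\Phi$ by $\Phi''=\psi$ and $\Phi(0)=\Phi'(0)=0$. Since $\int_0^\infty\psi=4$, we have
$0\le\Phi(y)\le4y$. The exponent $5/4$ is chosen large enough for $\psi$ to be integrable, and
small enough for the damping to prevail in \eqref{deriv} below. On $\Omega\times\mathbb{R}$ we
consider the functions
$$
q=\frac{\partial_s\widetilde u}{1+\widetilde u},\qquad \omega=\psi(\widetilde u)\,(1+|q|).
$$
The map $g\mapsto\widetilde g$ is linear and preserves positivity, so \eqref{onesided} implies
\begin{equation}\label{qlow}
\widetilde u\ge0,\qquad q\ge-1 .
\end{equation}
From the second equation in \eqref{system} we get
\begin{equation}\label{du}
\delta u=\delta v+\partial_s\delta v,\qquad
\delta u\cdot\delta v=|\delta v|^2+\frac12\partial_s|\delta v|^2 .
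\end{equation}

Everything will be estimated in terms of the dissipation
$$
Q(s)=\eps(s)\int_\Omega\omega\,|\delta v|^2\,d\mu .
$$

\begin{lemma}\label{lem:energy}
We have
$$
\int_{\mathbb{R}}Q(s)\,ds\le192\,\|f\|_1 .
$$
\end{lemma}

\begin{proof}
Consider the energy
$$
\mathcal{E}(s)=\int_{\R}\Phi(u)\,dw_k+\frac\eps2\int_\Omega\psi(\widetilde u)\,|\delta v|^2\,d\mu .
$$
By \eqref{system}, Lemma \ref{lem:chain} (a) and \eqref{du}, the derivative of the first term is
\begin{align*}
-\eps\langle\Phi'(u),\D v\rangle_k&=-\eps\int_\Omega\psi(\widetilde u)\,\delta u\cdot\delta v\,d\mu\\
&=-\eps\int_\Omega\psi(\widetilde u)\,|\delta v|^2\,d\mu
-\frac\eps2\int_\Omega\psi(\widetilde u)\,\partial_s|\delta v|^2\,d\mu .
\end{align*}
We have $\partial_s\eps=2\eps/\kappa$ and
$\partial_s\psi(\widetilde u)=-\frac54q\,\psi(\widetilde u)$. So the derivative of the second term
is
$$
\eps\int_\Omega\Big(\frac1\kappa-\frac58q\Big)\psi(\widetilde u)\,|\delta v|^2\,d\mu
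+\frac\eps2\int_\Omega\psi(\widetilde u)\,\partial_s|\delta v|^2\,d\mu .
$$
The integrals containing $\partial_s|\delta v|^2$ cancel, and we arrive at
\begin{equation}\label{deriv}
\mathcal{E}'(s)=-\eps\int_\Omega\Big(1-\frac1\kappa+\frac58q\Big)\psi(\widetilde u)\,
|\delta v|^2\,d\mu .
\end{equation}
Since $\kappa\ge3$ and $q\ge-1$,
$$
1-\frac1\kappa+\frac58q\ge\frac23+\frac58q\ge\frac{1+|q|}{48}.
$$
Thus $Q\le-48\,\mathcal{E}'$. Now $\mathcal{E}\ge0$, and by Lemma \ref{lem:system}
$$
\lim_{s\to-\infty}\mathcal{E}(s)=\int_{\R}\Phi(f)\,dw_k\le4\|f\|_1 .
$$
The lemma follows by integration.
\end{proof}

There is no upper bound for $q$, but the weight $\omega$ is bounded in the mean.

\begin{lemma}\label{lem:omega}
At every point of $\Omega$ and for every $s\in\mathbb{R}$,
$$
\int_s^{s+1}\omega(t)\,dt\le4 .
$$
\end{lemma}

\begin{proof}
By \eqref{qlow} we have $1+|q|\le3+q$. Hence
$\omega\le3+(1+\widetilde u)^{-9/4}\partial_t\widetilde u$. The last term is the derivative in $t$
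of $-\frac45\psi(\widetilde u)$, a function with values in $[-\frac45,0]$.
\end{proof}

The derivatives of $\varphi$ are supported in $[1,2]$. Consequently
\begin{equation}\label{phib}
|\varphi'(\widetilde u)|+|\varphi'(\widetilde u)|^2+|\varphi''(\widetilde u)|
+\big|\partial_t\varphi'(\widetilde u)\big|+\big|\partial_t\varphi''(\widetilde u)\big|
\lesssim\omega .
\end{equation}
We put
$$
\overline Q(s)=\int_s^{s+1}Q(t)\,dt,
$$
so that $\int_{\mathbb{R}}\overline Q\lesssim\|f\|_1$ by Lemma \ref{lem:energy}. We shall show that
each of the three terms under the integral in \eqref{key} is $\lesssim\overline Q(s)$. In the
integrals below $u$, $v$, $\omega$ and $\eps$ are evaluated at $t\in[s,s+1]$, unless another
argument is shown, and $\rho_s(t)=\rho(t-s)$. Note that $\eps(s)\le\eps(t)\le e^{2/3}\eps(s)$ for
such $t$.

\begin{proof}[Proof of Theorem \ref{thm:key}: the estimate for $\D^{1/2}U$]
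By \eqref{defU} and Lemma \ref{lem:chain} (a),
$$
\|\D^{1/2}U(s)\|_2^2=\int\rho_s\,\langle\varphi(u),\D U(s)\rangle_k\,dt
=\int_\Omega V\cdot\delta U(s)\,d\mu,
$$
where
$$
V=\int\rho_s\,\varphi'(\widetilde u)\,\delta u\,dt .
$$
Since $\|\delta U(s)\|_{L^2(\mu)}=\|\D^{1/2}U(s)\|_2$, it follows that
$\|\D^{1/2}U(s)\|_2\le\|V\|_{L^2(\mu)}$. Using \eqref{du} and integrating by parts in $t$, we get
$$
V=\int\Big[\rho_s\,\varphi'(\widetilde u)-\partial_t\big(\rho_s\,\varphi'(\widetilde u)\big)\Big]
\delta v\,dt .
$$
By \eqref{phib}, the Cauchy-Schwarz inequality and Lemma \ref{lem:omega},
$$
|V|^2\lesssim\Big(\int_s^{s+1}\omega\,|\delta v|\,dt\Big)^2
\le4\int_s^{s+1}\omega\,|\delta v|^2\,dt .
$$
Integration over $\Omega$ gives $\eps(s)\|\D^{1/2}U(s)\|_2^2\lesssim\overline Q(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}: the decomposition of $\partial_sU$]
Let $g\in\Sch$. By \eqref{defU} and \eqref{system},
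$$
\langle\partial_sU(s),g\rangle_k=\int\rho_s\,\langle\varphi'(u)\,\partial_tu,g\rangle_k\,dt
=-\int\rho_s\,\eps\,\langle\varphi'(u)g,\D v\rangle_k\,dt .
$$
We apply Lemma \ref{lem:chain} (a) with $\Psi(y_1,y_2)=\varphi'(y_1)y_2$ and obtain
$$
\langle\partial_sU(s),g\rangle_k=\int_\Omega H(s)\,\widetilde g\,d\mu
+\int_\Omega K(s)\cdot\delta g\,d\mu,
$$
where
$$
H(s)=-\int\rho_s\,\eps\,\varphi''(\widetilde u)\,\delta u\cdot\delta v\,dt,\qquad
K(s)=-\int\rho_s\,\eps\,\varphi'(\widetilde u)\,\delta v\,dt .
$$
The maps $H$ and $K$ are continuous from $\mathbb{R}$ into $L^1(\mu)$ and $L^2(\mu)$, respectively.
By Lemma \ref{lem:chain} (b) and (c), the identity \eqref{eqU} holds with
$$
F(s)=\Pi_1H(s),\qquad Z(s)=\eps(s)^{-1/2}\,\Pi_2K(s).
$$

To estimate $H$ we again use \eqref{du} and integrate by parts in $t$:
$$
H(s)=\int\Big[\frac12\partial_t\big(\rho_s\,\eps\,\varphi''(\widetilde u)\big)
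-\rho_s\,\eps\,\varphi''(\widetilde u)\Big]|\delta v|^2\,dt .
$$
By \eqref{phib} and the bound $0\le\partial_t\eps\le\eps$, the expression in square brackets is at
most a constant times $\eps\omega$ in absolute value. Therefore
$$
\|F(s)\|_1\le\|H(s)\|_{L^1(\mu)}\lesssim\overline Q(s).
$$
For $K$, the Cauchy-Schwarz inequality and \eqref{phib} give
$$
|K(s)|^2\lesssim\int_s^{s+1}\eps^2\,|\varphi'(\widetilde u)|^2\,|\delta v|^2\,dt
\lesssim\eps(s)\int_s^{s+1}\eps\,\omega\,|\delta v|^2\,dt,
$$
whence
$$
\|Z(s)\|_2^2\le\eps(s)^{-1}\|K(s)\|_{L^2(\mu)}^2\lesssim\overline Q(s).
$$
Integrating the three estimates in $s$ we obtain \eqref{key}, and Theorem \ref{thm:key} is proved.
\end{proof}

\end{document}
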